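\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathsf L}
\newcommand{\nm}[1]{\|#1-\id\|}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\dist}{dist}

\title[Conservative diffeomorphism groups of finite regularity]{Simplicity of volume preserving and Hamiltonian diffeomorphism groups of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every integer $r\ge2$, the volume preserving or symplectic $C^r$ diffeomorphisms of a closed connected manifold that are isotopic to the identity with zero flux form a simple group. This extends the theorems of Thurston and Banyaga to finite regularity.
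\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge2$, endowed with a $k$-form $\Omega$ which is either a volume form or a symplectic form. A diffeomorphism $f$ is called \emph{conservative} if $f^*\Omega=\Omega$. The identity component $\G^r(M)$ of the group of conservative $C^r$ diffeomorphisms carries the flux homomorphism
\[
\Flux:\G^r(M)\longrightarrow H^{k-1}(M;\R)/\Gamma ,
\]
where $\Gamma$ is the group of fluxes of loops. Our purpose is to prove that, for every integer $r\ge 2$,
\begin{equation}\label{aim1}
[\G^r(M),\G^r(M)]=\ker\Flux
\end{equation}
and that
\begin{equation}\label{aim2}
\ker\Flux\ \text{ is a simple group.}
\end{equation}

\medskip

For $r=\infty$, \eqref{aim1}--\eqref{aim2} are due to Thurston in the case of volume forms with $n\ge3$, see \cite[Chapter 5]{B2}, and to Banyaga \cite{B1} in the symplectic case. To our knowledge, they were not known for any finite $r\ge1$. The smooth proofs rest on a theorem of Herman \cite{H}, which loses derivatives. When no form is preserved, finite regularity was treated by Mather \cite{M1,M2} for $r\neq n+1$. His method reduces the $C^r$ norm by conjugating with a dilation, and a dilation is not conservative. A second difficulty is that the constraint is nonlinear. If $\id+v$ is conservative, then $\id+v/2$ and $\id+\chi v$, with $\chi$ a cut-off function, in general are not. The usual way of restoring the Jacobian \cite{Mo,DM} is free of loss in H\"older spaces, but not in $C^r$.

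\medskip

The key step is an accurate passage between the constraint and its linearization. We start from the device used by Mainini and Percivale \cite[Section 6]{MP} to build recovery sequences in incompressible elasticity. They mollify a divergence-free field $w$ and follow its flow. By the transport formula for volumes, the result is exactly incompressible, and it differs from $\id+w$ by a quadratic error, at the price of one more derivative. We use such flows for the smooth part of a diffeomorphism. For the rough part no derivative can be spared, so we apply the transport formula along the path $g_t=\id+S_tv$ traced by the mollifications of $v$ themselves, from $g_0=\id+v$ to $g_1=\id$. For volumes this gives
\[
\det(I+Dv)-1=\operatorname{div}\Phi(v),\qquad \Phi(v):=-\int_0^1\operatorname{adj}(Dg_t)\,\partial_tg_t\,dt .
\]
We show that $\|\Phi(v)-v\|_{C^r}\le C\|v\|_{C^r}^2$ for small $v$ if $r\ge2$, and that $\Phi$ can be made to respect supports. Conservative maps can then be divided and cut as if they were vector fields.

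With this tool we reduce the $C^r$ norm of a small conservative map by any prescribed factor, without changing its class modulo commutators. First we split the map into many factors and translate them at random, which makes the derivatives of order $r$ small outside a set of small measure. Then we cut out the part that lives on this set, split it again, and move the factors apart by linear maps. Linear maps commute with dilations, so infinitely many such reductions can be performed at once on regions that shrink to the origin.

\medskip

Simplicity of transformation groups has a long history, for which we refer to \cite{An,E,B2}. For measure preserving homeomorphisms, the analogue of \eqref{aim2} was proved by Fathi \cite{F} when $n\ge3$, and it fails on the two-dimensional disc \cite{CHS}. Contactomorphisms, which do admit dilations, are treated in \cite{R} in the smooth case and in \cite{Ts,O} in finite regularity. Smoothing and pasting of conservative systems of integer regularity are studied in \cite{Av,Te}.

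Several of our steps adapt known ideas. The estimate for $\Phi$ is related to paralinearization \cite{Bo}, and our mollifier is the one behind Bogovski\u\i's formula, see \cite{CM}. Random translations and spectral gaps are classical tools in the study of invariant linear functionals \cite{MS,Ma}. Divergence-free truncations appear in \cite{BDF}, and our packing argument is modeled on the nonblocking networks of \cite{FFP}. Infinite products with shrinking supports go back to \cite{An,F}. The main external input is the restricted spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, which extends work of Bourgain and Yehudayoff \cite{BY}.

\subsection*{Plan of the paper}
Section 2 contains the definitions and the main theorem, and Section 3 the preliminaries. In Section 4 we linearize the constraint and deduce a fragmentation lemma. The two steps of the norm reduction occupy Sections 5 and 6. In Section 7 we iterate them and prove the theorem.

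\section{Main result}

We fix an integer $r\ge2$ for the whole paper.

\subsection*{Assumptions on the manifold}
Let $M$ be a smooth connected $n$-manifold and let $\Omega$ be a smooth $k$-form on $M$. We assume one of the following:
\begin{equation}\tag{V}\label{V}
n\ge3,\quad k=n,\quad \Omega\text{ is a volume form};
\end{equation}
\begin{equation}\tag{S}\label{S}
n\ge2,\quad k=2,\quad \Omega\text{ is a symplectic form}.
\end{equation}
Area forms on surfaces fall under \eqref{S}. On open subsets of $\R^n$, $\Omega$ always denotes the standard form with constant coefficients.

For an open set $O\subset M$, we let $\G^r(O)$ be the group of endpoints of paths of conservative $C^r$ diffeomorphisms that start at the identity, are continuous in the $C^r$ topology, and are supported in a fixed compact subset of $O$.

\subsection*{The flux and Calabi homomorphisms}
We recall the two classical invariants, see \cite{B2}. Let $M$ be closed. For a $C^2$ homotopy $F:[0,1]\times M\to M$, the $(k-1)$-form
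\[
\mathcal I(F):=\int_0^1\iota_{\partial_t}F^*\Omega\,dt
\qquad\text{satisfies}\qquad d\,\mathcal I(F)=F_1^*\Omega-F_0^*\Omega .
\]
It is closed if $F_0$ and $F_1$ are conservative, and its cohomology class is then called the flux of $F$. By Stokes' theorem, the flux depends only on the homotopy class of $F$ with fixed ends, so it is defined for continuous $F$ as well. It is additive under concatenation and under composition of paths in $\G^r(M)$. Dividing by the group $\Gamma$ of fluxes of loops, we obtain the surjective homomorphism $\Flux$.

Let now $M=\R^n$ and assume \eqref{S}. Put $\lambda:=\frac12\Omega(x,\cdot)$. For $f\in\G^r(\R^n)$ there is a unique compactly supported function $h_f$ with $dh_f=f^*\lambda-\lambda$. We set
\[
\Cal f:=\int_{\R^n}h_f\,dx .
\]
Since $h_{fg}=h_f\circ g+h_g$, this is a homomorphism. Up to normalization, it is the Calabi homomorphism. Under \eqref{V} we agree that $\Cal\equiv0$.

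\subsection*{Statement of the main result}
We define
\[
\K^r(M):=\begin{cases}\ker\Flux&\text{if $M$ is closed},\\ \ker\Cal&\text{if }M=\R^n.\end{cases}
\]

\begin{theorem}\label{main}
Assume \eqref{V} or \eqref{S}, and let $M$ be closed or equal to $\R^n$. For every integer $r\ge2$, the group $\K^r(M)$ is simple and it coincides with the commutator subgroup of $\G^r(M)$.
\end{theorem}

\begin{remark}\rm
For instance, the identity component of the group of volume preserving $C^r$ diffeomorphisms of $S^n$ is simple for all $n\ge2$ and $r\ge2$. So is the group of Hamiltonian $C^r$ diffeomorphisms of any closed connected symplectic manifold, understood as the kernel of the flux.
\end{remark}

\begin{remark}\rm
Under \eqref{V} the proof does not use Thurston's theorem. Under \eqref{S}, Banyaga's theorem is used only in the last lines, to dispose of a finite product of smooth flows.
\end{remark}

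\begin{remark}\rm
We make no claim for $r=1$ or for H\"older classes. The assumption $r\ge2$ is essential to our proof of Lemma \ref{linearization}.
\end{remark}

\section{Notation and preliminary results}

On $\R^n$ we use the maximum norm and the associated operator norm. Cubes have sides parallel to the axes, and they are closed unless otherwise stated. The side of $Q$ is $\ell(Q)$, and $tQ$ is the concentric closed cube of side $t\ell(Q)$. We write $\|\cdot\|$ for the $C^r$ norm and $C^r_Q$ for the space of $C^r$ vector fields on $\R^n$ that are supported in $Q$. On $C^r_Q$ the norms $\|u\|$ and $\|D^ru\|_\infty$ are equivalent, uniformly for $\ell(Q)\le40$. Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $n$ and $r$, unless otherwise stated. We fix
\[
U:=10e_1+[-1,1]^n,\qquad Z:=\{x\in\R^n:1\le|x|\le20\},\qquad \Delta(x):=x/2,
\]
so that $6U$ and $\Delta(U)$ are contained in $Z$. We also fix a smooth probability density $\rho$ with compact support in $(-1,1)^n$, and we put $\rho_\delta:=\delta^{-n}\rho(\cdot/\delta)$.

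Every point of $M$ has a smooth chart in which $\Omega$ is standard. A \emph{coordinate cube} is a cube $Q$ in such a chart, with $\ell(Q)\le1$ and with $8Q$ contained in the chart.

\subsection*{Composition}
If $\nm g$ is small enough, then $g$ is a diffeomorphism and the chain rule gives
\begin{gather}
\|u\circ g\|\le C\|u\|,\qquad \nm{g^{-1}}\le C\nm g,\qquad \|u\circ g-u\|\le C\|u\|_{C^{r+1}}\nm g,\label{comp1}\\
\|D^r(u\circ g)-(D^ru)\circ g\|_\infty+\|u\circ g-u\|_{C^{r-1}}\le C\|u\|\,\nm g.\label{comp2}
\end{gather}
From the identity
\begin{equation}\label{telescope}
f_N\cdots f_1-\id=\sum_{i=1}^N(f_i-\id)\circ f_{i-1}\cdots f_1
\end{equation}
we obtain by induction that
\begin{equation}\label{comp3}
\nm{f_N\cdots f_1}\le C\sum_{i=1}^N\nm{f_i}
\end{equation}
whenever the sum is small enough, uniformly in $N$. If the supports are pairwise disjoint, the sum may be replaced by the maximum.

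\subsection*{Admissible fields and their flows}
In both cases \eqref{V} and \eqref{S}, the map $w\mapsto\iota_w\Omega$ is an isomorphism from vectors onto $(k-1)$-forms. We call a field $w$ \emph{admissible} if $d\iota_w\Omega=0$, and we call $\alpha$ a \emph{potential} of $w$ if $\iota_w\Omega=d\alpha$. Under \eqref{V}, admissible means divergence-free. The flow of an admissible field is conservative.

Let $\varphi_A$ denote the time-one map of a field $A$, and let $[A,B]:=DB\,A-DA\,B$. Suppose that $A$ and $B$ are compactly supported, with $C^{r+3}$ norms at most $t$, where $t$ is small. Taylor's formula gives $\varphi_A=\id+A+\frac12DA\,A+O(t^3)$ in $C^r$, and hence
\begin{equation}\label{bracket}
\varphi_A\varphi_B\varphi_A^{-1}\varphi_B^{-1}=\id-[A,B]+O(t^3)\qquad\text{in }C^r .
\end{equation}

Let $\LL$ be the group of conservative linear maps of $\R^n$, that is, the special linear or the symplectic group. It is connected and it acts transitively on $\R^n\setminus\{0\}$. On any given bounded set, each $T\in\LL$ agrees with an element of $\G^r(\R^n)$. To see this, write $T$ as a product of exponentials and cut off the potentials of the corresponding linear fields far away. The same is true for translations.

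\subsection*{Primitives}
Put $q:=n+1$, so that $W^{m+1,q}$ embeds into $C^m$. The regularized Poincar\'e and Bogovski\u\i\ operators on a cube gain one derivative in the scale $W^{m,q}$, see \cite{CM}. On a closed manifold, so does the primitive given by Hodge theory. We shall use the following consequences, where $Q$ is a fixed cube and the constants depend also on $Q$, $m$, $M$.
\begin{itemize}
\item[(P1)] A closed $C^r$ form $\beta$ of positive degree on $Q$ has a primitive $\alpha$ with $\|\alpha\|_{C^r(Q)}\le C\|\beta\|_{W^{r,q}(Q)}$.
\item[(P2)] Let $\beta\in C^m(\R^n)$, $m\ge1$, be supported in $Q$. If $\beta$ is a closed form of degree between $1$ and $n-1$, or an $n$-form with zero integral, then it has a primitive $\alpha$ supported in $Q$ with $\|\alpha\|_{C^m}\le C\|\beta\|_{C^m}$.
\item[(P3)] An exact $C^r$ form $\beta$ on a closed manifold $M$ has a primitive $\alpha$ with $\|\alpha\|\le C\|\beta\|$.
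\end{itemize}

\subsection*{Linearization of the Calabi homomorphism}
Assume \eqref{S}. Let $f=\id+v\in\G^r(\R^n)$ and an admissible field $w$ be supported in $U$, with $\|v\|\le\eps\le1$ and $\|v-w\|\le C\eps^2$. Let $\alpha$ be the potential of $w$ that is supported in $U$. Then, in the uniform norm,
\[
f^*\lambda-\lambda=\iota_w\Omega+d\big(\tfrac12\Omega(x,w)\big)+O(\eps^2)=d\big(\alpha-\tfrac12x\cdot\nabla\alpha\big)+O(\eps^2).
\]
Since $h_f$ is supported in $U$, we get
\begin{equation}\label{cal}
\Cal f=\Big(1+\frac n2\Big)\int\alpha\,dx+O(\eps^2).
\end{equation}
In particular, by taking a smooth potential with suitable integral, we find a smooth Hamiltonian flow $(\psi_t)_{t\in\R}$ supported in $U$ such that
\begin{equation}\label{psi}
\Cal\psi_t=t .
\end{equation}

\subsection*{Expansion of small sets}
The group $\LL$ is a connected simple Lie group and its rational points are dense. We apply \cite[Corollary C]{BIS} to its homogeneous space $\R^n\setminus\{0\}$, which carries the invariant Lebesgue measure. The statement is as follows. For every compact set $B\subset\R^n\setminus\{0\}$ and every neighborhood of $I$ in $\LL$, there are a finite subset $S_0$ of that neighborhood and a finite dimensional space $E\subset L^2(B)$ such that the operator
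\[
\mathcal Pu:=\frac1{2\#S_0}\sum_{T\in S_0}(u\circ T+u\circ T^{-1})
\]
satisfies
\begin{equation}\label{gap}
\|\mathcal Pu\|_{L^2}\le\tfrac12\|u\|_{L^2}\qquad\text{for every $u\in L^2(B)$ orthogonal to $E$}.
\end{equation}

\begin{lemma}\label{expansion}
For every $\kappa>0$ there are $\eta_0>0$ and a finite list $S$ of elements $T\in\LL$ with $|T-I|\le1/100$, possibly with repetitions, such that
\begin{equation}\label{exp}
\frac1{\#S}\sum_{T\in S}|TA\cap A'|\le\kappa\,|A|^{1/2}|A'|^{1/2}
\end{equation}
for all measurable sets $A\subset5U$ and $A'\subset\R^n$ with $|A|\le\eta_0$.
\end{lemma}

\begin{proof}
Choose $m$ with $(2/3)^m\le\kappa$. Apply \eqref{gap} with $B=6U$ and with a neighborhood so small that all words of length at most $m$ in $S_0^{\pm1}$ are within $1/100$ of $I$. Let $\Pi$ be the orthogonal projection onto $E$. As $E$ is finite dimensional, $\|\Pi u\|_{L^2}\le\frac16\|u\|_{L^2}$ whenever $u\in L^2(B)$ vanishes outside a set of small enough measure. For such $u$ we have $\|\mathcal Pu\|_{L^2}\le\frac23\|u\|_{L^2}$.

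For $j\le m$, the function $\mathcal P^j\mathbf 1_A$ vanishes outside a subset of $B$ of measure at most $(2\#S_0)^m|A|$. Hence $\|\mathcal P^m\mathbf 1_A\|_{L^2}\le\kappa|A|^{1/2}$ if $\eta_0$ is small. We let $S$ be the list of the words of length $m$ and take the scalar product with $\mathbf 1_{A'}$.
\end{proof}

\section{Linearization of the constraint}

The next lemma is a counterpart of \cite[Lemma 6.1]{MP} without loss of derivatives.

\begin{lemma}\label{linearization}{\bf (Linearization)}.
Let $Q$ be a cube with $\ell(Q)\le40$ and let $v\in C^r(8Q,\R^n)$ with $\|v\|\le1$. There is a map $\Psi=\Psi_{Q,v}$ from the unit ball of $C^r_Q$ to $C^r_Q$ such that $\Psi(0)=0$ and
\begin{gather}
(\id+v+u)^*\Omega-(\id+v)^*\Omega=d\iota_{\Psi(u)}\Omega,\label{lin1}\\
\|\Psi(u)-\Psi(u')-(u-u')\|\le C\big(\|v\|+\|u\|+\|u'\|\big)\|u-u'\|.\label{lin2}
\end{gather}
The constant does not depend on $Q$.
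\end{lemma}

\begin{proof}
If $Q=c+[-a,a]^n$, we replace $v$ by $a^{-1}(v(c+a\,\cdot)-v(c))$ and each $u\in C^r_Q$ by $a^{-1}u(c+a\,\cdot)$. Identity \eqref{lin1} involves only first derivatives and is unaffected. The norm of $v$ grows at most by a constant factor, and norms in $C^r_Q$ are multiplied by a factor comparable to $a^{r-1}$. It is therefore enough to treat $Q=[-1,1]^n$, with $v,u,u'$ in a ball of fixed radius.

\textbf{Step 1: the mollifier.} For $u\in C^r(8Q)$ and $x\in2Q$ let
\[
A_tu(x):=\int\rho(z)\,u\big(x+t(x-z)\big)\,dz,\qquad S_t:=(1-t^2)(2A_t-A_{2t}),
\]
where $0\le t\le2$ for $A_t$ and $0\le t\le1$ for $S_t$. Then $S_1u=0$, and $S_tu\to u$ in $C^r(2Q)$ as $t\to0$. For $t>0$, $S_tu$ is smooth in $(t,x)$. The point $x$ lies on the segment from $z$ to $x+t(x-z)$. By convexity of $Q$, if $u$ vanishes outside $Q$, then so does $S_tu$. We claim that on $2Q$
\begin{equation}\label{moll}
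\|S_tu\|_{C^r}+t\|S_tu\|_{C^{r+1}}+\|\partial_tS_tu\|_{C^{r-1}}+t^{-1}\|\partial_tS_tu\|_{\infty}\le C\|u\| .
\end{equation}
The bound on the first term is clear, and the second follows by moving one derivative onto $\rho$. The third follows from
\[
\partial_tA_tu(x)=\int\rho(z)\,Du\big(x+t(x-z)\big)(x-z)\,dz .
\]
The same formula shows that $|\partial_t(2A_t-A_{2t})u|\le Ct\|D^2u\|_\infty$, which gives the fourth.

\textbf{Step 2: a multilinear estimate.} Let $u_0,\dots,u_p\in C^r(8Q)$ be scalar functions of norm at most $1$, with $1\le p\le k-1$. Let $a_t$ be a product of $p$ first order partial derivatives, one of each of $S_tu_1,\dots,S_tu_p$. Since $r\ge2$, \eqref{moll} yields
\[
\|a_t\|_{C^{r-1}}+t\|a_t\|_{C^r}+\|\partial_ta_t\|_\infty\le C .
\]
We claim that $\int_\delta^1a_t\,\partial_tS_tu_0\,dt$ converges in $C^r(2Q)$ as $\delta\to0$, to a limit of norm at most $C$. Its derivatives of order at most $r$ are sums of terms
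\[
\int_\delta^1\partial^{\mu}a_t\;\partial^{\mu'}\partial_tS_tu_0\,dt,\qquad|\mu|+|\mu'|\le r .
\]
If $\mu'=0$, the two factors are $O(1/t)$ and $O(t)$. If $1\le|\mu'|\le r-1$, both are bounded. If $|\mu'|=r$, then $\mu=0$, and an integration by parts in $t$ turns the term into
\[
-a_\delta\,\partial^{\mu'}S_\delta u_0-\int_\delta^1\partial_ta_t\;\partial^{\mu'}S_tu_0\,dt .
\]
In each case the term is bounded by $C$ and converges uniformly. This proves the claim.

\textbf{Step 3: the transport formula.} Put $g_t:=\id+S_tv$ and define a field $\Phi(v)$ on $2Q$ by
\[
\iota_{\Phi(v)}\Omega:=-\int_0^1\Omega\big(\partial_tg_t,\,Dg_t\,\cdot\,,\dots,Dg_t\,\cdot\,\big)\,dt .
\]
Since $\Omega$ is closed, the exterior derivative of the integrand is $\partial_t(g_t^*\Omega)$. Therefore
\[
d\iota_{\Phi(v)}\Omega=(\id+v)^*\Omega-\Omega .
\]
Expanding $Dg_t=I+DS_tv$, we find $\Phi(v)=v+P(v)$, where the components of $P(v)$ are linear combinations of the integrals of Step 2, evaluated at components of $v$. So $P$ is a sum of bounded homogeneous polynomials of degrees $2,\dots,k$ from $C^r(8Q)$ to $C^r(2Q)$.

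We set $\Psi(u):=\Phi(v+u)-\Phi(v)$. This field vanishes on $2Q\setminus Q$ because $S_tu$ does, and we extend it by zero. Both \eqref{lin1} and \eqref{lin2} follow.
\end{proof}

We fix a small $\eps_1=\eps_1(n,r)>0$ such that, for $\|v\|\le\eps_1$, the map $u\mapsto\Psi(u)-u$ is $\frac12$-Lipschitz on the ball of radius $4\eps_1$. By the contraction principle, every $b\in C^r_Q$ with $\|b\|\le2\eps_1$ has a unique preimage $\Psi^{-1}(b)$ in that ball. The map $\Psi^{-1}$ is $2$-Lipschitz, and
\begin{equation}\label{inverse}
\|\Psi_{Q,v}^{-1}(b)-b\|\le C\big(\|v\|+\|b\|\big)\|b\| .
\end{equation}

\begin{lemma}\label{splitting}{\bf (Splitting)}.
Let $f$ be conservative and supported in a cube $Q$ with $\ell(Q)\le40$, and let $\nm f\le\eps\le\eps_1$. Then:
\begin{itemize}
\item[i)] there is an admissible $w\in C^r_Q$ with $\|w\|\le2\eps$ and $\|f-\id-w\|\le C\eps^2$;
\item[ii)] $f\in\G^r(O)$ for every open set $O\supset Q$;
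\item[iii)] for every $N\ge1$ we have $f=f_N\cdots f_1$, where the $f_i$ are conservative, are supported in $Q$, and satisfy $\nm{f_i}\le C\eps/N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Psi=\Psi_{Q,0}$ and $w:=\Psi(f-\id)$. This gives i). By \eqref{lin1}, the maps $g_t:=\id+\Psi^{-1}(tw)$, $0\le t\le1$, are conservative. They join $\id$ to $f$ and satisfy $\|g_t-g_s\|\le4\eps|t-s|$. This gives ii), and iii) follows from \eqref{comp1} with
\[
f_i:=g_{i/N}\,g_{(i-1)/N}^{-1}=\id+(g_{i/N}-g_{(i-1)/N})\circ g_{(i-1)/N}^{-1}.\qedhere
\]
\end{proof}

In the next lemma $M$ carries a fixed Riemannian metric, which is Euclidean if $M$ is a cube. A map $f$ close to the identity can be written as $f=\exp\xi$ for a small vector field $\xi$. We call $t\mapsto\exp(t\xi)$ the \emph{short homotopy} to $f$, and $\nm f$ stands for $\|\xi\|$.

\begin{lemma}\label{fragmentation}{\bf (Fragmentation)}.
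Let $M$ be closed or an open cube of $\R^n$. Let $X\subset M$ be compact and let $\mathcal O$ be an open cover of $M$. There are coordinate cubes $Q_1,\dots,Q_m$, each contained in a member of $\mathcal O$, and a constant $C_*$ with the following property. Let $f$ be conservative, supported in $X$ and sufficiently $C^r$-close to the identity. If $M$ is closed, assume that the short homotopy to $f$ has zero flux. Then $f=f_1\cdots f_m$, where $f_i$ is conservative, is supported in $Q_i$, and satisfies $\nm{f_i}\le C_*\nm f$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $M$, $X$ and $\mathcal O$. Cover $X$ by the interiors of finitely many cubes $B_i$ such that $Q_i:=2B_i$ is a coordinate cube contained in a member of $\mathcal O$. Take a smooth partition of unity $(\chi_i)$ on $X$ subordinate to these interiors. Let $X':=M$ if $M$ is closed, and otherwise let $X'\subset M$ be a cube containing all the $B_i$. We append further cubes of the same kind, with $\chi_i:=0$, until the interiors of $B_1,\dots,B_m$ cover $X'$. Let $(\chi_i')$ be a subordinate partition of unity on a neighborhood of $X'$.

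Write $f=\exp\xi$ and $g_i:=\exp((\chi_1+\dots+\chi_i)\xi)$. Then $g_0=\id$, $g_m=f$, and $g_i=g_{i-1}$ outside $B_i$. By Lemma \ref{linearization},
\[
g_i^*\Omega-g_{i-1}^*\Omega=d\beta_i,\qquad \operatorname{supp}\beta_i\subset B_i,\qquad\|\beta_i\|\le C\|\xi\|,
\]
with $\beta_i=0$ for the appended cubes. The form $\beta:=\sum_i\beta_i$ is closed and supported in $X'$.

We claim that $\beta=d\alpha$, with $\alpha$ supported in $X'$ and $\|\alpha\|\le C\|\xi\|$. If $M$ is a cube, this is (P2). If $M$ is closed, consider the homotopy $F^i_t:=\exp((\chi_1+\dots+\chi_{i-1}+t\chi_i)\xi)$. The form $\beta_i-\mathcal I(F^i)$ is closed and supported in $B_i$, so it is exact by (P2). The concatenation of the $F^i$ is homotopic to the short homotopy, which has zero flux. Thus $\beta$ is exact, and (P3) proves the claim.

The forms $d(\chi_j'\alpha)=\chi_j'\beta+d\chi_j'\wedge\alpha$ are of class $C^r$. We put
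\[
\gamma_i:=\sum_{j\le i}\big(\beta_j-d(\chi_j'\alpha)\big).
\]
Then $g_i^*\Omega-\Omega=d\gamma_i$ and $\|\gamma_i\|\le C\|\xi\|$. Moreover $\gamma_0=\gamma_m=0$, and $\gamma_i=\gamma_{i-1}$ outside $B_i$.

We now correct all the $g_i$ by the same procedure. Given $\delta>0$, cover $\bigcup_iB_i$ by the interiors of finitely many coordinate cubes $P$ with $\operatorname{diam}8P\le\delta$, divided into $m_0$ families of pairwise disjoint cubes. By using fine grids in finitely many fixed charts, we can take $m_0$ independent of $\delta$. We fix $\delta$ with $m_0\delta<\min_i\dist(B_i,M\setminus Q_i)$, and a subordinate partition of unity $(\zeta_P)$.

Let $g$ be close to the identity and let $\gamma$ be a small $C^r$ form of degree $k-1$ supported in $\bigcup_iB_i$. We go through the families in order. In each cube $P$ of the current family, we write the current map as $\id+v$ and add to it $\Psi_{P,v}^{-1}(b)$, where $\iota_b\Omega=-\zeta_P\gamma$. By \eqref{lin1}, the final map $\widetilde g$ satisfies
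\[
\widetilde g^{\,*}\Omega=g^*\Omega-d\gamma,\qquad\nm{\widetilde g}\le C\big(\nm g+\|\gamma\|\big).
\]
It equals $g$ if $\gamma=0$, and its value at a point depends only on the values of $(g,\gamma)$ within distance $m_0\delta$ of that point.

Applying this to $(g_i,\gamma_i)$, we obtain conservative maps $\widetilde g_i$ with $\widetilde g_0=\id$, $\widetilde g_m=f$, and $\widetilde g_i=\widetilde g_{i-1}$ outside $Q_i$. The maps $f_i:=\widetilde g_{i-1}^{\,-1}\widetilde g_i$ are as required.
\end{proof}

\section{Averaging}

In this section and the next one we work in $\R^n$. Let $\nu\in\N$, let $\T\subset\LL$ be a finite set containing $I$, and let $0<\sigma\le\eps_1$. We say that $f'$ is a \emph{$(\nu,\T,\sigma)$-rearrangement} of $f$ if
\begin{equation}\label{rearr}
f=a_1\cdots a_\nu,\qquad f'=a'_{\pi(1)}\cdots a'_{\pi(\nu)},\qquad a_i'=T_ia_iT_i^{-1},
\end{equation}
where $\pi$ is a permutation, $T_i\in\T$, the maps $a_i$ are conservative with $\nm{a_i}\le\sigma$, and all the $a_i$ and $a_i'$ are supported in $Z$. Trivial factors are allowed, so $\nu$ and $\T$ can always be enlarged. Since $T_i$ agrees on $Z$ with an element of $\G^r(\R^n)$, we have $\Cal f'=\Cal f$.

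We first realize a mollified field, up to a small error, by commutators of flows.

\begin{lemma}\label{flows}
Let $\eps$ be small enough and let $\delta:=\eps^{1/30}$. Let $f$ be conservative and supported in $U$, with $\nm f\le\eps$ and $\Cal f=0$. Let $w$ be given by {\rm Lemma \ref{splitting}} and put $s:=\rho_\delta*w$. Then there is a product $c$ of $n+1$ commutators such that
\[
\|c-\id+s\|\le C\eps^{11/10}.
\]
The entries of the commutators are conservative, are supported in $3U$, and are within $C\eps^{11/30}$ of the identity in $C^r$.
\end{lemma}

\begin{proof}
By cutting off potentials, we fix smooth admissible fields $X_1,\dots,X_n$ supported in $3U$, with $X_l=e_l$ near $2U$. Under \eqref{V} we fix in the same way $X_0$, equal near $2U$ to $\Lambda x$, where $\Lambda:=\operatorname{diag}(1,\dots,1,1-n)$. Under \eqref{S} we put $X_0:=0$. We claim that
\begin{equation}\label{lie}
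s=\sum_{l=0}^n[X_l,Y_l]+e,\qquad\|Y_l\|_{C^{r+3}}\le C\eps\delta^{-4},\qquad\|e\|\le C\eps^2,
\end{equation}
for some admissible fields $Y_l$ supported in $2U$.

By (P2), $s$ has a potential $\alpha=\sum_{\#J=k-2}\alpha_J\,dx_J$ supported in $2U$, with $\|\alpha\|_{C^{r+4}}\le C\eps\delta^{-4}$. Put $m_J:=\int\alpha_J\,dx$ and $\rho_0:=\rho(\cdot-10e_1)$.

Under \eqref{V}, the number $\lambda_J:=\sum_{i\in J}\Lambda_{ii}$ equals $n-2$ or $-2$, so it is not zero. Let $Y_0$ be the field with potential $\alpha^0:=\rho_0\sum_J\lambda_J^{-1}m_J\,dx_J$. The Lie derivative of $\alpha^0$ along $X_0$ is a potential of $[X_0,Y_0]$. Since $\Lambda$ is traceless, the integrals of its coefficients are the $m_J$. We put $e:=0$.

Under \eqref{S}, $\alpha$ is a function, namely the mollification of the compactly supported potential of $w$. Its integral is $O(\eps^2)$ by \eqref{cal}. We put $Y_0:=0$ and let $e$ be the field with potential $\rho_0\int\alpha\,dx$.

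In both cases $s-[X_0,Y_0]-e$ has a potential whose coefficients have zero integral. By (P2), applied to each coefficient, this potential equals $\sum_{l=1}^n\partial_l\alpha^l$, with $\alpha^l$ supported in $2U$ and $\|\alpha^l\|_{C^{r+4}}\le C\eps\delta^{-4}$. Let $Y_l$ be the field with potential $\alpha^l$. As $[X_l,Y_l]=\partial_lY_l$, we obtain \eqref{lie}.

The fields $A_l:=\eps^{1/2}X_l$ and $B_l:=\eps^{-1/2}Y_l$ have $C^{r+3}$ norm at most $t:=C\eps^{11/30}$. By \eqref{bracket}, the commutator of $\varphi_{A_l}$ and $\varphi_{B_l}$ is $\id-[X_l,Y_l]+O(t^3)$ in $C^r$. Also, $\|[X_l,Y_l]\|_{C^{r+1}}\le Ct^2$. By \eqref{comp1} and \eqref{telescope}, the product of these commutators is $\id-s+O(t^3)$.
\end{proof}

\begin{lemma}\label{averaging}{\bf (Averaging)}.
Let $N\ge1$ and let $\eps$ be small enough, depending on $N$. Let $f$ be conservative and supported in $U$, with $\nm f\le\eps$ and $\Cal f=0$. Then $f$ has a $(3N+4n+4,\{I\},\eps^{1/40})$-rearrangement $f'$, supported in $3U$, such that
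\[
\nm{f'}\le C\eps,\qquad\|D^rf'\|_{L^1}\le C\eps N^{-1/2}.
\]
The constant $C$ does not depend on $N$.
\end{lemma}

\begin{proof}
We keep the notation of Lemma \ref{flows} and of its proof. By Lemma \ref{splitting}, $f=f_N\cdots f_1$ with $f_i=\id+v_i$, $v_i\in C^r_U$ and $\|v_i\|\le C\eps/N$. By \eqref{comp2} and \eqref{telescope} we have $\|\sum_iv_i-w\|_{C^{r-1}}\le C\eps^2$, whence
\begin{equation}\label{sum}
\Big\|\sum_i\rho_\delta*v_i-s\Big\|\le C\eps^2/\delta .
\end{equation}

Let $z_1,\dots,z_N$ be independent random vectors with density $\rho_\delta$. Let $\tau_i$ be the time-one map of $\sum_{l=1}^n(z_i)_lX_l$. Then $\nm{\tau_i}\le C\delta$, and $\tau_i$ is the translation by $z_i$ on $U$. Hence $\tau_if_i\tau_i^{-1}=\id+v_i(\cdot-z_i)$. We define
\[
y_0:=\id,\qquad y_i:=\tau_if_i\tau_i^{-1}y_{i-1},\qquad f':=c\,y_N .
\]
Reordering the factors of $f'$ so that each flow is next to its inverse gives back $f$. So $f'$ is a rearrangement of the required kind. By \eqref{comp3} we have $\nm{y_i}\le C\eps$ for all $i$. Since $\|s\|_{C^{r+1}}\le C\eps/\delta$, Lemma \ref{flows} and \eqref{comp1} give
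\begin{equation}\label{fprime}
\|f'-y_N+s\|\le C\eps^{11/10}.
\end{equation}
In particular $\nm{f'}\le C\eps$.

By \eqref{telescope} and \eqref{comp2}, for every $x$,
\[
D^ry_N(x)=\sum_{i=1}^ND^rv_i\big(y_{i-1}(x)-z_i\big)+O(\eps^2).
\]
Consider the random variables
\[
\xi_i(x):=D^rv_i\big(y_{i-1}(x)-z_i\big)-(\rho_\delta*D^rv_i)\big(y_{i-1}(x)\big).
\]
The point $y_{i-1}(x)$ depends only on $z_1,\dots,z_{i-1}$, so $\xi_i(x)$ has zero conditional expectation given these vectors. The $\xi_i(x)$ are therefore orthogonal. They are bounded by $C\eps/N$, so the expectation of $|\sum_i\xi_i(x)|^2$ is at most $C\eps^2/N$. Integrating over $3U$, we find a choice of the $z_i$ for which
\[
\Big\|\sum_i\xi_i\Big\|_{L^2(3U)}\le C\eps N^{-1/2}.
\]
The function $\rho_\delta*D^rv_i$ has Lipschitz constant at most $C\eps/(N\delta)$, and $|y_{i-1}(x)-x|\le C\eps$. Together with \eqref{sum}, this shows that $D^ry_N=\sum_i\xi_i+D^rs+O(\eps^2/\delta)$. By \eqref{fprime}, $D^rf'=\sum_i\xi_i+O(\eps^{11/10})$, and the result follows for $\eps\le N^{-5}$.
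\end{proof}

\section{Spreading}

We now turn smallness in $L^1$ into uniform smallness. The first lemma isolates the region where the derivatives of order $r$ are large.

\begin{lemma}\label{truncation}{\bf (Truncation)}.
Let $w\in C^r_{3U}$ be admissible with $\|w\|\le1$, and let $t\in(0,1)$. Assume that $t^{-1}\|D^rw\|_{L^1}$ is small enough. Then there are finitely many cubes $Q_j\subset4U$ and admissible fields $b_j\in C^r_{Q_j}$ such that
\[
\sum_j|Q_j|\le Ct^{-1}\|D^rw\|_{L^1},\qquad\|b_j\|\le C,\qquad\Big\|w-\sum_jb_j\Big\|\le Ct^{1/q}.
\]
The cubes can be divided into $m=m(n)$ families of pairwise disjoint cubes.
\end{lemma}

\begin{proof}
Let $E$ be the open set where the Hardy--Littlewood maximal function of $|D^rw|$ exceeds $t$, so that $|E|\le Ct^{-1}\|D^rw\|_{L^1}$. Take the slightly enlarged Whitney cubes $Q_j$ of $E$ and the associated partition of unity $(\chi_j)$, see \cite[Chapter VI]{St}. They form a locally finite cover of $E$, each of them meets a bounded number of others, and $|D^l\chi_j|\le C\ell_j^{-l}$ for $l\le r+1$, where $\ell_j:=\ell(Q_j)$. A fixed dilate of $Q_j$ meets the complement of $E$. Since $\|w\|\le1$, it follows that
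\begin{equation}\label{stop}
\int_{Q_j}|D^rw|^q\,dx\le C\int_{Q_j}|D^rw|\,dx\le Ct|Q_j| .
\end{equation}
We keep only the finitely many cubes that meet the compact set $\{|D^rw|\ge2t\}\subset E\cap3U$. They lie in $4U$ if $|E|$ is small. The assertions about their volume and their division into families are clear.

Let $p_j$ be the Taylor polynomial of $w$ of degree $r-1$ at the center of $Q_j$. It is admissible, because admissibility is a homogeneous first order linear equation with constant coefficients. We rescale $Q_j$ to a unit cube and use \eqref{stop}, Morrey's inequality and (P1). This gives a potential $\alpha_j$ of $w-p_j$ on $Q_j$ and the bounds
\[
|D^l(w-p_j)|\le C\ell_j^{\,r-l}t^{1/q}\quad(l\le r-1),\qquad|D^l\alpha_j|\le C\ell_j^{\,r+1-l}t^{1/q}\quad(l\le r).
\]
Define $b_j$ by
\[
\iota_{b_j}\Omega:=d(\chi_j\alpha_j)=\chi_j\,\iota_{w-p_j}\Omega+d\chi_j\wedge\alpha_j .
\]
Then $b_j\in C^r_{Q_j}$ is admissible and $D^rb_j=\chi_jD^rw+O(t^{1/q})$. By bounded overlap,
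\[
D^r\Big(w-\sum_jb_j\Big)=\Big(1-\sum_j\chi_j\Big)D^rw+O(t^{1/q}).
\]
We conclude by noting that $\sum_j\chi_j=1$ wherever $|D^rw|\ge2t$.
\end{proof}

In the following lemma, the point is that $S$ does not depend on the number of different sizes among the cubes.

\begin{lemma}\label{packing}{\bf (Packing)}.
For every $K\in\N$ there are $\eta>0$ and a finite set $S\subset\{T\in\LL:|T-I|\le1/100\}$ with the following property. Let $Q_j\subset4U$ be finitely many pairwise disjoint cubes of total volume at most $\eta$. Then there are $T_{j,1},\dots,T_{j,K}\in S$ and a coloring of the pairs $(j,i)$ with $8^n$ colors, such that the sets $T_{j,i}Q_j$ corresponding to distinct pairs of the same color are disjoint.
\end{lemma}

\begin{proof}
Take $S$ and $\eta_0$ from Lemma \ref{expansion}, with $\kappa$ such that
\begin{equation}\label{kappa}
8\cdot21^nK\kappa^2\le1 .
\end{equation}
Elements of $S$ are counted with multiplicity, and dyadic cubes are half-open. Let $P_j$ be the dyadic cube that contains the center of $Q_j$ and satisfies $\ell(Q_j)\le\ell(P_j)<2\ell(Q_j)$. Then $Q_j\subset3P_j$ and $V_0:=\sum_j|P_j|\le2^n\eta$. We choose $\eta$ so that $3\cdot2^n\eta\le\min\{\eta_0,1\}$.

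A \emph{cell} is a dyadic cube that meets $4U$ and whose side lies between $\min_j\ell(P_j)$ and $\max_j\ell(P_j)$. There are finitely many cells. Each of them lies in $5U$ and has volume at most $V_0$. For a cell $P$ and $T\in S$, let $R(P,T)$ be the dyadic cube of side $\ell(P)$ that contains the image under $T$ of the center of $P$. We have $T(3P)\subset7R(P,T)$.

\textbf{Step 1: reduction.} We shall select pairwise disjoint cells, called \emph{hosts}, such that each $P_j$ is contained in one of them. To each host $P$ we shall assign $T_{P,1},\dots,T_{P,K}\in S$, and we call the cubes $R(P,T_{P,i})$ its \emph{slots}. We require that
\begin{itemize}
\item[(a)] distinct pairs $(P,i)$ have distinct slots, and $7R\cap7R'=\emptyset$ whenever $R$ and $R'$ are slots of different sides.
\end{itemize}
This is sufficient. Indeed, color each slot by its position modulo $8$ in the dyadic grid of its own side. Then $7R\cap7R'=\emptyset$ for distinct slots of the same color. If $P_j\subset P$, put $T_{j,i}:=T_{P,i}$ and give $(j,i)$ the color of $R=R(P,T_{P,i})$. We have $T_{j,i}Q_j\subset7R$. Distinct pairs with the same slot give images of disjoint cubes under the same map, so these are disjoint too.

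\textbf{Step 2: the selection rule.} We say that a cell $P$ is \emph{crowded} by a set $O$ if $\dist(TP,O)\le5\ell(P)$ for more than half of the $T\in S$. We treat the sides in decreasing order and add hosts one at a time. Besides (a), we maintain the following properties:
\begin{itemize}
\item[(b)] each host $P$ is one of the $P_j$, or it is crowded by the union of the cubes $7R$ over the slots $R$ with $\ell(R)\ge\ell(P)$;
\item[(c)] the total volume $V$ of the hosts is at most $2V_0$.
\end{itemize}
A cell is \emph{free} if it is not contained in a host. Let $O_\ell$ be the union of the cubes $7R$ over the slots of side larger than $\ell$. When we begin to treat the side $\ell$, we shall also have that
\begin{itemize}
\item[(d)] no free cell of side $\ell$ is crowded by $O_\ell$.
\end{itemize}
At the start there are no hosts, and all four properties are trivial.

Suppose that we are treating the side $\ell$. If some free cell of side $\ell$ is one of the $P_j$, or is crowded by the union of the cubes $7R$ over all current slots, we make it a host. At this moment $V\le3V_0\le\eta_0$, so \eqref{exp} applies to every union of hosts.

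\textbf{Step 3: assignment of slots.} Say that $R$ is \emph{available} to a host $P$ of side $\ell$ if $R=R(P,T)$ for some $T\in S$ with $\dist(TP,O_\ell)>5\ell$. In this case $7R\cap O_\ell=\emptyset$. By (d), at least half of the $T\in S$ satisfy this inequality.

Take any $a$ hosts of side $\ell$, and let $a'$ be the number of cubes available to at least one of them. Apply \eqref{exp} to the union of these hosts and the union of the corresponding cubes $7R$. Since $T$ preserves volume, we get
\[
\tfrac12a\le\kappa\,(7^na\,a')^{1/2},
\]
and so $a'\ge Ka$ by \eqref{kappa}. By Hall's theorem, $K$ copies of each host of side $\ell$ can be matched to distinct available cubes. Such a matching can be reached from the previous one along augmenting paths, and then every cube that was a slot remains a slot. We use this matching to define anew the maps $T_{P,i}$ for the hosts of side $\ell$. Properties (a) and (b) hold.

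\textbf{Step 4: the volume bound.} Let $A$ be the union of the hosts that are not among the $P_j$, and let $A'$ be the union of the cubes $21R$ over all slots. Then $|A'|\le21^nKV$. If $\ell(R)\ge\ell(P)$ and $\dist(TP,7R)\le5\ell(P)$, then $TP\subset21R$. Hence (b) and \eqref{exp} give
\[
\tfrac12|A|\le\kappa\,\big(21^nKV|A|\big)^{1/2}.
\]
By \eqref{kappa}, $|A|\le V/2$. Since $V\le V_0+|A|$, property (c) is restored.

After finitely many additions, no free cell of side $\ell$ meets the selection rule. A free cell of side $\ell/2$ lies in a free cell of side $\ell$, so it is not crowded by $O_{\ell/2}$. This is (d) for the next side. When all the sides have been treated, every $P_j$ is contained in a host.
\end{proof}

\begin{lemma}\label{spreading}{\bf (Spreading)}.
For every $\theta>0$ there are $\nu$, $\T$ and $\gamma>0$ such that the following holds for all small enough $\eps$. If $f$ is conservative and supported in $3U$, with
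\[
\nm f\le\eps,\qquad\|D^rf\|_{L^1}\le\gamma\eps,
\]
then $f$ has a $(\nu,\T,C\eps)$-rearrangement $f'$, supported in $5U$, with $\nm{f'}\le\theta\eps$.
\end{lemma}

\begin{proof}
Let $t\in(0,1)$ and $K\in\N$ be parameters, and take $S$ and $\eta$ from Lemma \ref{packing}. Let $w\in C^r_{3U}$ be given by Lemma \ref{splitting}. Then $\|D^rw\|_{L^1}\le\gamma\eps+C\eps^2$. If $\gamma$ and $\eps$ are small in terms of $t$ and $\eta$, we may apply Lemma \ref{truncation} to $w/(2\eps)$. We obtain cubes $Q_j\subset4U$ of total volume at most $\eta$, and admissible fields $b_j\in C^r_{Q_j}$ with
\[
\|b_j\|\le C\eps,\qquad\Big\|f-\id-\sum_jb_j\Big\|\le C(t^{1/q}+\eps)\eps .
\]
Let $J_1,\dots,J_m$ be the index sets of the $m=m(n)$ families of disjoint cubes. We remove the fields $b_j$ one family at a time, by setting
\[
F_0:=f,\qquad F_p:=F_{p-1}+\sum_{j\in J_p}\Psi^{-1}_{Q_j,\,F_{p-1}-\id}(-b_j),\qquad p=1,\dots,m .
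\]
The terms of each sum have disjoint supports. By \eqref{lin1} and \eqref{inverse}, each $F_p$ is conservative, $\nm{F_p}\le C\eps$, and
\begin{equation}\label{good}
\nm{F_m}\le C(t^{1/q}+\eps)\eps .
\end{equation}
We have $f=F_mh_m\cdots h_1$, where $h_p:=F_p^{-1}F_{p-1}$ is supported in $\bigcup_{j\in J_p}Q_j$ and $\nm{h_p}\le C\eps$.

Fix $p$. By Lemma \ref{splitting}, the part of $h_p$ in the cube $Q_j$ is a product $g_{j,K}\cdots g_{j,1}$ of conservative maps supported in $Q_j$, with $\nm{g_{j,i}}\le C\eps/K$. Apply Lemma \ref{packing} to the family $(Q_j)_{j\in J_p}$. For $T\in S$ and a color $c$, let $a_{p,i,T,c}$ be the product of the $g_{j,i}$ over those $j\in J_p$ for which $T_{j,i}=T$ and $(j,i)$ has color $c$. Since the cubes are disjoint, $\nm{a_{p,i,T,c}}\le C\eps/K$ and
\[
h_p=\Big(\prod_{T,c}a_{p,K,T,c}\Big)\cdots\Big(\prod_{T,c}a_{p,1,T,c}\Big).
\]
For fixed $p$ and $c$, the maps $Ta_{p,i,T,c}T^{-1}$ have pairwise disjoint supports in $5U$. Their product $h'_{p,c}$ over $i$ and $T$ therefore satisfies $\nm{h'_{p,c}}\le C\eps/K$.

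The map $f':=F_m\prod_{p,c}h'_{p,c}$ is a rearrangement of $f$, with $\nu=1+8^nmK\#S$ and $\T=S\cup\{I\}$. There are only $8^nm$ pairs $(p,c)$, so \eqref{comp3} and \eqref{good} give
\[
\nm{f'}\le C\big(t^{1/q}+\eps+K^{-1}\big)\eps .
\]
It remains to choose $t$ and $K$ in terms of $\theta$, and then $\gamma$ and $\eps$.
\end{proof}

\section{Simplicity}

We first combine the results obtained so far, and then sum the resulting iteration.

\begin{lemma}\label{reduction}{\bf (Norm reduction)}.
There are $\nu$, $\T$ and $\eps_0>0$ with the following property. Let $f$ be conservative and supported in $U$, with $\Cal f=0$ and $\nm f\le\eps\le\eps_0$. Then there is a conservative map $f^+$ supported in $U$, with
\[
\Cal f^+=0,\qquad\nm{f^+}\le2^{-40r}\eps,
\]
such that $\Delta f^+\Delta^{-1}$ is obtained from $f$ by three successive $(\nu,\T,\eps^{1/40})$-rearrangements.
\end{lemma}

\begin{proof}
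Given $\theta>0$, take $\gamma$ from Lemma \ref{spreading}, and then take $N$ large in Lemma \ref{averaging}. For small $\eps$, these two lemmas lead from $f$, by two rearrangements, to a map $g$ supported in $5U$ with $\nm g\le C\theta\eps$.

Since $\LL$ is transitive on $\R^n\setminus\{0\}$, the interiors of the sets $T^{-1}\Delta(U)$, $T\in\LL$, cover $6U$. We apply Lemma \ref{fragmentation} with this cover, in the interior of $6U$ and with $X=5U$. We get $g=a_1\cdots a_m$, where $\nm{a_i}\le C\theta\eps$ and $T_ia_iT_i^{-1}$ is supported in $\Delta(U)$. Here $m$, the $T_i\in\LL$ and the constant depend only on $n$ and $r$. Define $f^+$ by
\[
\Delta f^+\Delta^{-1}:=(T_1a_1T_1^{-1})\cdots(T_ma_mT_m^{-1}).
\]
Conjugation by $\Delta$ preserves conservativity and multiplies $\Cal$ by a constant. So $f^+$ is conservative and $\Cal f^+=0$. Finally, $\nm{f^+}\le C\theta\eps$ with $C$ independent of $\theta$, and we choose $\theta$ accordingly.
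\end{proof}

\begin{lemma}\label{local}{\bf (Local perfectness)}.
There is an open ball $B\supset U$ such that every conservative map $f$ supported in $U$, with $\Cal f=0$ and $\nm f\le\eps_0$, belongs to $[\G^r(B),\G^r(B)]$.
\end{lemma}

\begin{proof}
Let $W:=[-20,20]^n$. Choose a ball $B\supset W$, centered at the origin, so large that each $T\in\T$ agrees on $W$ with some $\widehat T\in\G^r(B)$. We write $\langle g\rangle$ for the class of $g$ in the abelianization of $\G^r(B)$, in additive notation.

Let $\mathcal A$ be the group, under termwise composition, of the sequences $\mathbf a=(a_j)_{j\ge0}$ in $\G^r(B)$ such that $a_j$ is supported in $Z$ and $\sup_j2^{rj}\nm{a_j}<\infty$. For $p=0,\dots,4$, the sets $\Delta^j(Z)$ with $j\equiv p\pmod5$ are pairwise disjoint. Moreover,
\[
\nm{\Delta^ja_j\Delta^{-j}}\le2^{(r-1)j}\nm{a_j},
\]
which is summable in $j$. Hence the product
\[
\mathbf a^{(p)}:=\prod_{j\equiv p\ (\mathrm{mod}\ 5)}\Delta^ja_j\Delta^{-j}
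\]
converges in $C^r$. It belongs to $\G^r(B)$, because each factor does and so does a sufficiently remote tail, by Lemma \ref{splitting}. Each map $\mathbf a\mapsto\mathbf a^{(p)}$ is a homomorphism, and thus so is
\[
\Sigma(\mathbf a):=\sum_{p=0}^4\langle\mathbf a^{(p)}\rangle .
\]

Let $T\in\T$, and suppose that the maps $b_j:=Ta_jT^{-1}$ are supported in $Z$. Since $T$ commutes with $\Delta$, we have $\mathbf b^{(p)}=T\mathbf a^{(p)}T^{-1}=\widehat T\mathbf a^{(p)}\widehat T^{-1}$. Therefore $\Sigma(\mathbf b)=\Sigma(\mathbf a)$.

It follows that $\Sigma(\mathbf g')=\Sigma(\mathbf g)$ if, for every $j$, $g_j'$ is a $(\nu,\T,\eps_0^{1/40}2^{-rj})$-rearrangement of $g_j$. Indeed, this is immediate when the data $(\pi,T_1,\dots,T_\nu)$ in \eqref{rearr} do not depend on $j$, as the sequences of factors belong to $\mathcal A$. In general the data take finitely many values. We partition the indices accordingly, and write each sequence as the product of its restrictions to the classes, extended by the identity.

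Now let $f_0:=f$ and $f_{j+1}:=f_j^+$, where Lemma \ref{reduction} is applied with $\eps=2^{-40rj}\eps_0$. By what we have just proved,
\[
\Sigma\big((f_j)_{j\ge0}\big)=\Sigma\big((\Delta f_{j+1}\Delta^{-1})_{j\ge0}\big).
\]
The five infinite products on the right are those on the left, cyclically permuted, with the single factor $f_0$ deleted. Hence $\langle f_0\rangle=0$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Let $\mathcal N$ be a nontrivial normal subgroup of $\K^r(M)$. We show that $\mathcal N=\K^r(M)$.

\textbf{Step 1: local commutators.} We follow the classical argument, see \cite[Chapter 2]{B2}. If $O$ is the interior of a coordinate cube, then $\G^r(O)$ normalizes $\mathcal N$. For closed $M$ this holds because $\G^r(O)\subset\K^r(M)$ by (P2). For $M=\R^n$ it is trivial under \eqref{V}. For $M=\R^n$ under \eqref{S}, let $a\in\G^r(O)$ and $g\in\mathcal N$. By translating the flow in \eqref{psi}, we find $a'$ commuting with $g$ such that $\Cal(aa')=0$. Then $aga^{-1}=(aa')g(aa')^{-1}\in\mathcal N$.

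Take $g\in\mathcal N\setminus\{\id\}$ and $O$ as above with $g(O)\cap O=\emptyset$. For $a,b\in\G^r(O)$, the map $ga^{-1}g^{-1}$ commutes with $b$, so $[a,b]=[[a,g],b]\in\mathcal N$. Flows supported in coordinate cubes generate a group that acts transitively on $M$. Consequently, every point $x\in M$ has an open neighborhood $O_x$ with $[\G^r(O_x),\G^r(O_x)]\subset\mathcal N$.

We transport Lemma \ref{local} into $O_x$ by a homothety, a translation and a chart. This gives a coordinate cube $U_x$ centered at $x$ such that every conservative map $h$, supported in $U_x$ and close enough to the identity, can be written as
\begin{equation}\label{hn}
h=h'\psi,\qquad h'\in\mathcal N .
\end{equation}
Under \eqref{V}, $\psi=\id$. Under \eqref{S}, $\psi$ is the transported map $\psi_t$ from \eqref{psi}, with $t$ chosen to cancel the Calabi invariant. Note that $t$ is small by \eqref{cal}.

\textbf{Step 2: fragmentation.} Let $f\in\K^r(M)$ and let $(f_t)$ be a path from $\id$ to $f$ as in the definition of $\G^r(M)$. If $M$ is closed, we can arrange that all of its subpaths have zero flux. To do so, first choose the path with zero flux, and let $a(t)$ be the flux of its restriction to $[0,t]$. Choose smooth admissible fields $X_a$, depending linearly on $a\in H^{k-1}(M;\R)$, such that $\iota_{X_a}\Omega$ represents $a$. The path $s\mapsto\varphi_{X_{a(s)}}$, $0\le s\le t$, is homotopic with fixed ends to the flow of $X_{a(t)}$, so it has flux $a(t)$. We may therefore replace $f_t$ by $\varphi_{X_{a(t)}}^{-1}f_t$.

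Subdividing the path, we write $f$ as a product of conservative maps that are supported in a fixed compact set and are as close to the identity as we wish. If $M$ is closed, their short homotopies have zero flux. We apply Lemma \ref{fragmentation} to each of them, with the cover by the interiors of the $U_x$, working in a large open cube if $M=\R^n$. The lemma involves only finitely many $U_x$, which do not depend on the subdivision. So \eqref{hn} applies to all the fragments if the subdivision is fine enough. Since the maps $\psi$ normalize $\mathcal N$, we obtain
\[
f=f'\phi,\qquad f'\in\mathcal N,
\]
where $\phi$ is the product of the maps $\psi$.

\textbf{Step 3: conclusion.} Under \eqref{V} we have $\phi=\id$, so $f\in\mathcal N$. Under \eqref{S}, $\phi$ belongs to the group $\K^\infty$ of smooth Hamiltonian diffeomorphisms of $M$, with compact support and zero Calabi invariant if $M=\R^n$. This group is simple by Banyaga's theorem \cite{B1}. Its normal subgroup $\mathcal N\cap\K^\infty$ is nontrivial, as it contains the commutators of smooth Hamiltonian flows supported in $O_x$. Hence $\phi\in\mathcal N$, and again $f\in\mathcal N$.

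We have shown that $\K^r(M)$ is simple. It is not abelian, so it is perfect, and thus it is contained in $[\G^r(M),\G^r(M)]$. The opposite inclusion holds because $\K^r(M)$ is the kernel of a homomorphism to an abelian group. \hfill$\blacksquare$

\end{document}
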